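\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\ep{\varepsilon}
\def\hb{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\title{Minimal periods of even superquadratic\\ Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We show that central symmetry does not imply Rabinowitz's minimal period conjecture for first order systems. For $n\ge4$ and $T>0$ we construct a smooth even Hamiltonian on $\R^{2n}$, positive away from the origin and equal to $|z|^4$ near the origin and near infinity, with no solution of minimal period $T$. We also prove that, for even Hamiltonians which are ellipsoidal at infinity, a period can be missing only because of an exact resonance of odd order.}
\end{abstract}

\section{Introduction and main results}

Let $H\in C^\infty(\R^{2n},\R)$. We identify $\R^{2n}$ with $\C^n$, so that the standard symplectic matrix is multiplication by $i$, and study the system
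\begin{equation}\label{HS}
\dot z=i\nabla H(z).
\end{equation}
The following conditions on $H$ are classical.

(H1) $H\ge0$.

(H2) $H(z)=o(|z|^2)$ as $z\to0$.

(H3) For some $\theta>2$ we have $0<\theta H(z)\le\nabla H(z)\cdot z$ whenever $|z|$ is large.

\noindent In \cite{Rab} of 1978, P. Rabinowitz showed that they give a nonconstant $T$-periodic solution for every $T>0$. He conjectured that $T$ can be required to be the minimal period. I. Ekeland and H. Hofer \cite{EkH} proved this for strictly convex $H$, and D. Dong and Y. Long \cite{DoL} weakened the convexity assumption by index iteration.

A second line of work assumes symmetry:

(H4) $H(-z)=H(z)$.

\noindent One can then look for {\it symmetric} solutions, which satisfy
\begin{equation}\label{anti}
z(t+T/2)=-z(t).
\end{equation}
A nonzero solution of this kind has minimal period $T/k$ with $k$ odd. For second order systems with even potential, Y. Long \cite{Lon1} obtained $k\in\{1,3\}$ without convexity, and H. Duan and Y. Wu \cite{DuW} recently obtained minimal period $T$. For first order systems, D. Zhang \cite{Zha1} proved the conjecture when $H$ is even and $H''\ge0$; see \cite{Zha2} for a survey and for the reversible case. To our knowledge, it has remained open whether (H1)--(H4) suffice for first order systems. Our main result answers this.

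\medskip
{\bf Theorem 1.1.} {\it Let $n\ge4$ and $T>0$. There is an even function $H\in C^\infty(\R^{2n},\R)$ such that $H>0$ on $\R^{2n}\setminus\{0\}$, $H=|z|^4$ outside a compact subset of $\R^{2n}\setminus\{0\}$, and (\ref{HS}) has no solution of minimal period $T$, symmetric or not.}
\medskip

The symmetry is a real obstacle to such an example. Along a symmetric solution of minimal period $\tau$ the linearized system has period $\tau/2$. We call its fundamental matrix at time $\tau/2$ the {\it half-period monodromy}.

\medskip
{\bf Theorem 1.2.} {\it Let $n\ge1$ and let $H$ satisfy (H2) and (H4). Assume that $H=\Phi(Q)$ outside a compact set, where $Q$ is a positive definite quadratic form and $\Phi'(t)\to\infty$ as $t\to\infty$. Then for every $T>0$ there is a nonzero solution of (\ref{HS}), (\ref{anti}), of minimal period $T/k$, such that either $k=1$, or its half-period monodromy has an eigenvalue $\omega\ne-1$ with $\omega^k=-1$.}
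\medskip

Thus the conjecture holds for nonresonant even Hamiltonians of this class, and every example as in Theorem 1.1 must contain an exact resonance. Ours has resonances with $k=3$. We do not decide the even case for $n\le3$.

Our starting point is the method of W. Wang \cite{Wan} for symmetric closed characteristics. It treats (\ref{anti}) as an $S^1$-invariant variational problem of its own, and decomposes the odd iterates according to the roots of $-1$, following \cite{Lon2}. In Section 2 we use it to show that the signed number of symmetric solutions of minimal period $T$ is $-n$ after a small perturbation. This count is a form of the equivariant degree \cite{Ryb}, and the alternative in Theorem 1.2 is a symmetric version of the virtual periods of \cite{MaY}, \cite{CMY}. The count shows what has to be done for Theorem 1.1: each of the $n$ orbits must be absorbed into a degenerate odd iterate. Section 3 does this for all but one of them, by a resonant coupling similar to the one in Moser's example \cite{Mos}. The remaining orbit is the hard one, because of (H1), and is removed in Section 4. There the unwanted periodic orbits are destroyed by a monotone coordinate, as in Wilson's plug \cite{Wil}. Section 5 completes the proof.

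Multiplying $H$ by a constant, we work with $T=2\pi$. A {\it loop} of $H$ is a $2\pi$-periodic solution of (\ref{HS}), possibly constant. It is {\it simple} if its minimal period is $2\pi$. Loops differing by a time shift are identified. We write $I_j=|z_j|^2/2$, $\rho=\sum I_j$ and $Q_\omega=\sum\omega_jI_j$. A vector $\omega\in(0,\infty)^n$ is {\it nonresonant} if no entry is an integer. In that case the operator $-i\frac d{dt}-{\rm diag}(\omega)$ on $2\pi$-periodic functions has a bounded inverse from $L^2$ to $W^{1,2}$. Homology has rational coefficients.

\section{A variational structure for symmetric solutions}

In this section $H$ is as in Theorem 1.2. After a linear symplectic change of coordinates, $Q=Q_\omega$. Choose a large $E$ such that all the numbers $\Phi'(E)\omega_j$ are nonintegers greater than $1$. Change $\Phi$ on $[E,\infty)$ so that it is eventually affine and $\Phi'$ stays close to $\Phi'(E)$. The new Hamiltonian has no loops in $\{Q\ge E\}$. So we may assume that $H-Q_b$ is constant outside a compact set, where $b$ is nonresonant and all $b_j>1$.

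For $L>\max b_j$ let $X$ be the space of functions $\sum c_le^{ilt}$ with $c_l\in\C^n$, $l$ odd and $|l|\le L$. Give $X$ the $L^2$ inner product, and let $\Pi$ be the orthogonal projection onto $X$. Time shifts define an $S^1$-action, whose isotropy groups on $X\setminus\{0\}$ have odd order. The functional
$$A(z)=\int_0^{2\pi}\Big(\frac12(-i\dot z)\cdot z-H(z)\Big)dt$$
is invariant, and its gradient on $X$ is $-i\dot z-\Pi\nabla H(z)$. Since $H''(0)=0$, the origin is a nondegenerate critical point. The other critical points form a compact set.

Invariant functions with nondegenerate critical orbits are dense \cite{Was}. Hence there is an invariant function $\theta_L$, compactly supported in $X\setminus\{0\}$ and with $\|\theta_L''\|\le1/L$, such that all critical orbits of $\psi=A|_X+\theta_L$ are nondegenerate.

\medskip
{\bf Proposition 2.1.} {\it The function $\psi$ has a critical orbit with trivial isotropy.}
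\medskip

{\bf Proof.} For odd $k$ let $X^k$ be the fixed space of $\Z_k$, spanned by the modes with $k\mid l$. On $X^k$, the function $\psi$ differs from a nondegenerate quadratic form by a function with bounded gradient. Let $2d_\infty$ be the index of this form and $2d_0$ the Morse index of the origin in $X^k$. Their eigenvalues are $l-b_j$ and $l$ respectively, so
$$d_\infty-d_0=\sum_j\#\{l\ {\rm odd}\ :\ k\mid l,\ 0<l<b_j\}.$$
The negative bundles of the nonzero critical orbits are orientable, because the isotropy is odd. The equivariant Morse relations (cf. \cite{Cha}) on $X^k$ therefore read
$$\frac{t^{2d_0}}{1-t^2}+\sum_{O}t^{{\rm ind}(O)}=\frac{t^{2d_\infty}}{1-t^2}+(1+t)U(t).$$
Here $O$ runs through the nonzero critical orbits in $X^k$, and $U$ has nonnegative coefficients. Since $(1+t)U$ is a polynomial, so is $U$. Putting $t=-1$ gives $\sum_O(-1)^{{\rm ind}(O)}=d_0-d_\infty$.

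The indices of $O$ in $X^k$ and in $X$ have the same parity. Indeed, they differ by the dimension of a real representation of $\Z_k$ without nonzero fixed vectors, and $k$ is odd. Let $\nu_m$ be the sum of $(-1)^{{\rm ind}(O)}$ over the critical orbits with isotropy exactly $\Z_m$. We have shown that
$$\sum_{m\ {\rm odd},\ k\mid m}\nu_m=-\sum_{m\ {\rm odd},\ k\mid m}\#\{j: b_j>m\}\qquad\hbox{for all odd }k.$$
Downward induction gives $\nu_m=-\#\{j:b_j>m\}$. In particular $\nu_1=-n\neq0$. \hb

{\bf Proof of Theorem 1.2.} Let $z_L$ be a critical point given by Proposition 2.1. It satisfies
$$-i\dot z_L=\Pi\nabla H(z_L)-\nabla\theta_L(z_L),\qquad \|\nabla\theta_L(z_L)\|\le\|z_L\|/L .$$
As $b$ is nonresonant, the $z_L$ are bounded in $W^{1,2}$. A subsequence converges uniformly, as $L\to\infty$, to a solution $z$ of (\ref{HS}), (\ref{anti}). If $z=0$, then a subsequence of $z_L/\|z_L\|$ converges to a nonzero solution of $\dot\xi=0$ satisfying (\ref{anti}), which is impossible. So $z$ has minimal period $\tau=2\pi/k$ with $k$ odd, and $z(t+\tau/2)=-z(t)$.

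Suppose $k>1$. The function $z_L(\cdot+\tau)-z_L$ is nonzero, since $z_L$ has trivial isotropy. Let $\xi_L$ be its normalization in $L^2$. Then $-i\dot\xi_L=\Pi(S_L\xi_L)+O(1/L)$ in $L^2$, where $S_L\to H''(z)$ uniformly. A subsequence converges uniformly to a nonzero solution $\xi$ of the linearized system with
$$\xi(t+\pi)=-\xi(t),\qquad \sum_{j=0}^{k-1}\xi(t+j\tau)=0 .$$
The second identity shows that $\xi$ is not $\tau$-periodic. Thus the half-period monodromy $P$ satisfies $P^k\xi(0)=-\xi(0)$ and $P\xi(0)\ne-\xi(0)$. Since $P$ is diagonalizable over $\C$ on $\ker(P^k+1)$, it has the required eigenvalue. \hb

\section{Transitions between quadratic Hamiltonians}

In this section we show how to raise the remaining frequencies above $1$ without creating simple loops, once one frequency exceeds $1$. The first lemma is a form of Yorke's estimate \cite{Yor}.

\medskip
{\bf Lemma 3.1.} {\it Let $\mu=\sum k_jI_j$ with $k_j\in\Z$, and let $R_t$ be its flow. Let $F$ be an $R_t$-invariant $C^2$ function with $\|F''\|<1$ on an invariant open set. Then the loops of $\mu+F$ in this set are the curves $R_tz$ with $\nabla F(z)=0$.}
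\medskip

{\bf Proof.} A curve $z(t)$ is a loop of $\mu+F$ if and only if $\zeta(t)=R_{-t}z(t)$ is a loop of $F$. Then $\ddot\zeta=iF''(\zeta)\dot\zeta$, so $\|\ddot\zeta\|_{L^2}<\|\dot\zeta\|_{L^2}$ unless $\dot\zeta=0$. Wirtinger's inequality gives $\|\dot\zeta\|_{L^2}\le\|\ddot\zeta\|_{L^2}$. \hb

Call a smooth function on $\C^n$ {\it admissible} if it is even, vanishes at $0$, is positive elsewhere, and has no simple loop. For nonresonant $\omega,\omega'$ we write $\omega\to\omega'$ if some admissible function equals $Q_\omega$ near $0$ and $Q_{\omega'}$ outside a compact set.

This relation is transitive. To see this, replace the second function $H$ by $R^2H(z/R)$ with $R$ large, and glue the two functions along a sphere near which both equal the same $Q_{\omega'}$. The sphere is invariant, so every loop belongs to one of the two pieces.

\medskip
{\bf Lemma 3.2.} {\it Let $\omega,\omega'$ be nonresonant. Then $\omega\to\omega'$ in each of the following cases.

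(i) Some admissible $H$ equals $Q_\omega$ near $0$, and $H-Q_{\omega'}$ and its gradient are bounded.

(ii) For every $j$, $\omega_j>1$ if and only if $\omega_j'>1$.}
\medskip

{\bf Proof.} (i) Take $Q_{\omega'}+\chi(|z|^2/R^2)(H-Q_{\omega'})$, where $\chi$ is a cut-off function equal to $1$ near $0$. The gradient of the second term is bounded uniformly for $R\ge1$. Hence all loops lie in a ball independent of $R$, and for large $R$ they are loops of $H$.

(ii) We may assume that only the entry $\omega_j$ changes. Take $\sum_{l\ne j}\omega_lI_l+w(\eta\log\rho)I_j$, where $w$ is monotone, equals $\omega_j$ near $-\infty$ and equals $\omega_j'$ near $+\infty$. All $I_l$ are conserved, and the frequencies are $\omega_l+O(\eta)$ for $l\neq j$, and $w+O(\eta)$. For small $\eta$, a loop lies on the $z_j$-axis, where the frequency is positive and never $1$. \hb

Let $\omega^{(k)}$ be the vector whose first $k$ entries are $3/2$ and whose other entries are $1/2$.

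\medskip
{\bf Proposition 3.3.} {\it We have $\omega^{(k)}\to\omega^{(k+1)}$ for $1\le k<n$.}
\medskip

{\bf Proof.} Renumber the coordinates so that $z_1$ is the one whose frequency is to be raised, and $z_2$ has frequency $3/2$. Let $\omega_j\in\{1/2,3/2\}$, $j\ge3$, be the other frequencies. Put
$$H=I_1+3I_2+\sum_{j\ge3}\omega_jI_j+\delta F,\qquad
F=2I_1s(\rho)-S(\rho)+\kappa\chi(\rho)\frac{{\rm Re}(z_1^3\bar z_2)}{\rho}.$$
Here $s=-1$ on $[0,2]$, $s=1$ on $[R,\infty)$, $|\rho s'|\le\kappa/2$, and $S(\rho)=\int_0^\rho s$. The cut-off $\chi$ equals $1$ on $[2,R]$ and vanishes outside $[1,2R]$, and $|\rho\chi'|$ is bounded by an absolute constant. We first choose $\kappa>0$ so small that the gradient of the last term of $F$ has norm at most $|z|/2$. Then we choose $R$ and $s$, and finally a small $\delta>0$.

The function $H$ is even and positive off the origin. For $j\ge3$, $I_j$ is conserved and $z_j$ rotates with speed $\omega_j+O(\delta)$. So every loop lies in $\C^2$. By Lemma 3.1, it is an orbit of $I_1+3I_2$ through a critical point of $F|_{\C^2}$.

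We claim that every such critical point has $z_1=0$. For $\rho\notin[2,R]$ the first two terms of $F$ equal $\pm(I_1-I_2)$ up to a constant, so $|\nabla F|\ge|z|/2$. For $\rho\in[2,R]$, suppose $z_1\ne0$. By invariance we may take $z_1=x>0$. The derivative of $F$ with respect to ${\rm Im}\,z_1$ is $3\kappa x^2{\rm Im}\,z_2/\rho$, so $z_2=b$ is real. On the real plane, $F=x^2s-S+\kappa x^3b/\rho$, and
$$bF_x+xF_b=x^2\Big(2xb\,s'+\kappa\frac{x^4+3b^4}{2\rho^2}\Big)\ge x^2\Big(-\kappa+\frac32\kappa\Big)>0 .$$
We used $|xb|\le\rho$ and $x^4+3b^4\ge3\rho^2$. This proves the claim.

Hence all loops have period $2\pi/3$, and $H$ is admissible. Its frequencies are $(1-\delta,3+\delta,\omega_j+\delta)$ near $0$. Outside a compact set it is quadratic up to a constant, with frequencies $(1+\delta,3-\delta,\omega_j-\delta)$. Lemma 3.2 completes the proof. \hb

\section{Removing the first symmetric orbit}

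Proposition 3.3 needs an oscillator whose frequency is already greater than $1$. This section provides one.

\medskip
{\bf Proposition 4.1.} {\it For $n\ge4$ we have $\omega^{(0)}\to\omega^{(1)}$.}
\medskip

Fix $\ep=1/20$. Choose a smooth convex function $f$ on $[0,\infty)$ with $f(0)=0$ and
$$f'=\tfrac12\ \hbox{near }0,\qquad f'(1)=1,\qquad 0<f''(1)<\tfrac14,\qquad f'=1+\tfrac\ep2\ \hbox{near }\infty .$$
Put $a=1-f(1)>0$ and $d(\rho)=f(\rho)-\rho+a$. Then $d$ decreases strictly from $a$ to $0$ on $[0,1]$, and $d'\le\ep/2$ everywhere. Fix $\rho_0\in(0,1)$ such that
\begin{equation}\label{rho0}
d(\rho)-3\rho>a/2\qquad\hbox{for }0\le\rho\le\rho_0 .
\end{equation}
On $\C^4$ consider
$$H_0=f(\rho)-\ep(I_2+I_3+I_4).$$
Its only nonconstant loop is $\gamma(t)=(\sqrt2e^{it},0,0,0)$. We shall remove $\gamma$ by an even perturbation.

We first construct a pair of Darboux coordinates $(p,q)$ which are {\it even} functions. On $\C^3$ we use the notation
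$$\rho=I_1+I_2+2I_3,\qquad K_0=f(\rho)-\ep(I_2+I_3),\qquad \iota(z)=(-z_1,-z_2,z_3).$$
For $0<r_1^2<\rho_0/3$ let $D=\{|p+iq|<r_1\}$ and
$$Z=\{\rho_0/3<\rho<3,\ |z_3|<r_1\},\qquad Z_1=\{\rho_0/2\le\rho\le2,\ |z_3|\le r_1/2\}.$$
The only loop of $K_0$ in $Z$ is $(\sqrt2e^{it},0,0)$, which we also call $\gamma$. Indeed, the frequency of $z_2$ is never an integer. So a loop has $z_2=0$ and hence $z_1\neq0$. This forces $\rho=1$, and then $z_3$ has frequency $2-\ep$ and vanishes.

\medskip
{\bf Lemma 4.2.} {\it There is an even function $H_1$ on $\C^4$, positive off the origin and equal to $H_0$ outside a compact subset of $\C^4\setminus\{0\}$, whose only nonconstant loop is $\gamma$. For small $r_1$ there is a symplectic embedding of $Z\times D$ in $\C^4$, taking $\gamma\times\{0\}$ to $\gamma$, in which $-{\rm id}$ becomes $\iota\times{\rm id}$ and
$$H_1=K_0(z)-\tfrac\ep2(p^2+q^2).$$}

{\bf Proof.} Write $u=(z_3,z_4)$ and $v=(z_2,z_3,z_4)$. Near the shell $\{u=0,\ \rho_0/4\le\rho\le4\}$ consider the map
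$$\Psi_0(z)=\Big(z_1,\ z_2,\ \frac{z_1z_3+z_2z_4}{|(z_1,z_2)|},\ \frac{\bar z_1z_4-\bar z_2z_3}{|(z_1,z_2)|}\Big).$$
It is unitary in $u$, and it carries the circle action with weights $(1,1,1,1)$ to the one with weights $(1,1,2,0)$. Its differential is symplectic at all points of the shell.

We correct it by Moser's argument, as in the symplectic neighborhood theorem \cite{Wei}. The radial homotopy in $u$ gives an invariant primitive, of size $O(|u|^2)$, for the difference of the two symplectic forms. We obtain an equivariant symplectomorphism $\Psi_1=\Psi_0+O(|u|^2)$ near the shell. Denote the new coordinates by primes. The Hamiltonians of the two circle actions agree on the shell, so $\rho=I_1'+I_2'+2I_3'$. The time $\pi$ map $-{\rm id}$ becomes $\iota\times{\rm id}$. Moreover, the invariant function
$$\Delta=\ep(I_2+I_3+I_4)-\ep(I_2'+I_3'+I_4')$$
is $O(|u|^2|v|)$, and so $\nabla\Delta=O(|u||v|)$.

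Let $H_1=H_0+\beta(\rho)\chi(|u|^2/r^2)\Delta$. Here $\beta$ is a cut-off supported in $(\rho_0/4,4)$ and equal to $1$ on $[\rho_0/3,3]$, and $\chi$ is a cut-off equal to $1$ near $0$. Then $|\nabla(H_1-H_0)|\le Cr|v|$ with $C$ independent of $r$. Along a loop of $H_1$, $\rho$ is constant and
$$\dot v=i(f'(\rho)-\ep)v+O(r|v|).$$
The number $f'(\rho)-\ep$ has distance at least $\ep/2$ from $\Z$. So $v=0$ when $r$ is small, and the loop is a loop of $H_0$. Positivity also holds for small $r$. Finally, take $p+iq=z_4'$ and $r_1$ much smaller than $r$. \hb

From now on we work in $Z\subset\C^3$. Put
$$\mu=I_1+3I_2,\qquad R_t(z)=(e^{it}z_1,e^{3it}z_2,z_3).$$
Note that $R_\pi=\iota$.

\medskip
{\bf Lemma 4.3.} {\it There is a symplectomorphism $\Psi$ of $Z$, supported in any given neighborhood of $\gamma$, which commutes with $\iota$, fixes the $z_1$-axis pointwise, and satisfies
$$K_0\circ\Psi=f(\mu)-\ep(I_2+I_3)\qquad\hbox{near }\gamma .$$}

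{\bf Proof.} Use the symplectic coordinates $\theta=\arg z_1$, $\rho$ and $w=(e^{-i\theta}z_2,e^{-2i\theta}z_3)$. Then $K_0=f(\rho)-\ep|w|^2/2$, and $\iota$ is the shift $\theta\mapsto\theta+\pi$. Let $\Lambda(\theta)={\rm diag}(e^{-2i\theta},e^{2i\theta})$. The map $(\theta,\rho,w)\mapsto(\theta,\mu,\Lambda(\theta)w)$ is symplectic, and it transforms $K_0$ as required.

Since $SU(2)$ is simply connected, there is a smooth homotopy $\Lambda_s$ of $\pi$-periodic loops in $SU(2)$ from the identity to $\Lambda$. Let $G_s(\theta,w)$ be the quadratic Hamiltonian in $w$ generating $s\mapsto\Lambda_s(\theta)$. Its time one map has the form $(\theta,\rho+k(\theta,w),\Lambda(\theta)w)$ with $k$ quadratic in $w$. At most one map of this form is symplectic, so it is the map above. Multiply $G_s$ by a cut-off function of $(\rho-1)^2+|w|^2$, and let $\Psi$ be the resulting time one map. \hb

Given a family $L_s$ of Hamiltonians, the {\it slope} of a loop $z$ of $L_s$ is the mean value of $\partial_sL_s$ along $z$. The next lemma is the core of the construction. The loop $\gamma$ keeps a positive slope until it merges with a threefold iterate, and all other simple loops have negative slope.

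\medskip
{\bf Lemma 4.4.} {\it Let $0<\sigma<a/2$. There is a continuous family $L_s$, $0\le s\le2$, of $\iota$-invariant functions on $Z$, smooth on $[0,1]\times Z$ and on $[1,2]\times Z$, with $L_0=K_0$ and the following properties.

(i) $|L_s-K_0|\le5\sigma$ and $|\partial_sL_s|\le5\sigma$. Outside a fixed compact subset of the interior of $Z_1$, $L_s-K_0$ depends only on $s$.

(ii) No simple loop has slope zero.

(iii) At $s=0$ the loop $\gamma$ has positive slope. At $s=1$ the two one-sided slopes of every loop are nonzero and have the same sign. At $s=2$ every loop has negative slope.}
\medskip

{\bf Proof.} By (i), all loops will lie in the compact set $Z_1$. We write $x=|z_1|$.

\smallskip
{\bf Step 1.} {\it A band joining $\gamma$ to a circle of period $2\pi/3$.}

On $\{z_3=0\}$ we have $K_0-\mu+a=d(\rho)-(2+\ep)I_2$. For fixed $x<\sqrt2$, this expression decreases strictly in $|z_2|$ from $d(x^2/2)>0$ to $-\infty$. So the values of $|z_2|$ for which it lies in $(0,\sigma)$ form a nonempty interval. This interval contains $0$ when $x$ is near $\sqrt2$, and does not when $x$ is near $0$.

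A partition of unity now gives a smooth function $B\ge0$ on $[0,\infty)$ with the following properties. It equals a constant $B_0>0$ on some interval $[0,2x_0]$, it vanishes near $[\sqrt2,\infty)$, and the compact set
$$M=\{R_t(x,B(x),0):\ 0\le x\le\sqrt2,\ t\in\R\}$$
satisfies $0<K_0-\mu+a<\sigma$ on $M\setminus\gamma$. By (\ref{rho0}) and $d'\le\ep/2$, we have $\rho_0<\rho\le1$ on $M$. So $M$ lies in the interior of $Z_1$.

Choose $\Psi$ as in Lemma 4.3, with support inside $Z_1$ and meeting $M$ only in the $z_1$-axis. It suffices to construct the family for $K=K_0\circ\Psi$ and compose it with $\Psi^{-1}$. The function $F^0=K-\mu+a$ satisfies
\begin{equation}\label{F0}
0<F^0<\sigma\ \hbox{ on }M\setminus\gamma,\qquad F^0=d(\mu)-\ep(I_2+I_3)\ \hbox{ near }\gamma .
\end{equation}

\smallskip
{\bf Step 2.} {\it Model functions near $M$.}

Near $M$ define an $R_t$-invariant $C^2$ function $m=\chi(x)m_0+(1-\chi(x))m_1$, where
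\begin{align*}
m_0&=\delta\Big(x^3-\frac{{\rm Re}(z_1^3\bar z_2)}{|z_2|}+(|z_2|-B_0)^2\Big),\\
m_1&=\vartheta(x)\,\big|z_2-B(x)z_1^3/x^3\big|^2 .
\end{align*}
The cut-off $\chi$ equals $1$ on $[0,x_0]$ and is supported in $[0,2x_0)$. The smooth function $\vartheta$ takes values in $[\delta,1/4]$, equals $\delta$ near the support of $B$, and equals $1/4$ near $\sqrt2$. Both $m$ and $\nabla m$ vanish on $M$. Fix $\delta>0$ so small that $\|m''\|\le1/2$ on $M$.

For fixed $z_1\ne0$, the function $z_2\mapsto m$ has a nondegenerate minimum at $z_2=B(x)z_1^3/x^3$. For $x\le x_0$ we have $m=m_0$ explicitly. Hence, in a small neighborhood of $M$, a point with $z_1\neq0$ at which the $z_2$-gradient of $m$ vanishes is of one of two types:

(A) $z_2=B(x)z_1^3/x^3$. Then $\nabla m=0$.

(B) $x\le x_0$ and $z_2=-B_0z_1^3/x^3$. Then $\partial m/\partial x=6\delta x^2$.

Choose a smooth function $\ell_*$ which vanishes on $[0,\sqrt2]$ and has positive derivative on $(\sqrt2,\infty)$. Put
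$$F_*=\int_0^xt\,\ell_*(t)\,dt-m-\tfrac12I_3 .$$
Near $M$, the critical set of $F_*$ is exactly $M$. On $M$ we have $F_*=0$ and $\|F_*''\|\le1/2$.

At $\gamma$, the Hessians of $F^0$ and $F_*$ are diagonal with respect to the radial $z_1$-direction, the $z_2$-plane and the $z_3$-plane. Their eigenvalues there are
\begin{equation}\label{hess}
(2f''(1),\,-\ep,\,-\ep)\qquad\hbox{and}\qquad(0,\,-\tfrac12,\,-\tfrac12),
\end{equation}
respectively. By (\ref{F0}) and (\ref{hess}), $M$ has an $R_t$-invariant open neighborhood $N$, with closure in the interior of $Z_1$, on which the description (A), (B) holds, $M$ is the critical set of $F_*$, and
$$\|F_*''\|\le\tfrac34,\qquad 0<F^0-F_*<2\sigma\ \hbox{ off }\gamma .$$

Let $N'\subset N$ be a compact invariant neighborhood of $M$ which is the closure of its interior. Choose smooth invariant functions $\chi_N$ and $E$ as follows. We have $0\le\chi_N\le1$, $\chi_N=1$ on $N'$, and ${\rm supp}\,\chi_N\subset N$. We have $0\le E\le\sigma$, $E^{-1}(0)=N'$, and $E=\sigma$ outside $N$. For a function $F$ on $N$ write
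$$K[F]=\chi_N(\mu-a+F)+(1-\chi_N)(K-\sigma).$$

Next choose a smooth concave function $\ell_1:[0,\infty)\to[0,1]$ with $\ell_1'>0$ and $\ell_1(x)=3\delta x$ near $0$. For small $\eta>0$ put
$$\ell(x)=\eta\,\ell_1(x/\eta)+\ell_*(x),\qquad\lambda_1=\ell(\sqrt2)\in(0,\eta].$$
For $|\lambda|\le\lambda_1$ define
$$F_\lambda=\int_0^xt\,(\ell(t)-\lambda)\,dt-m-\tfrac12I_3-u_\eta ,$$
where the constant $u_\eta=O(\eta)$ is chosen so that $F_{\lambda_1}=0$ on $\gamma$. The terms $\delta x^3$ cancel near $z_1=0$, so $F_\lambda$ is smooth. Concavity gives $0\le y\ell_1'(y)\le\ell_1(y)\le1$. Hence $F_\lambda-F_*=O(\eta)$ in $C^2$.

For small $\eta$, Lemma 3.1 applies to $\mu+F_\lambda$ on $N$. A critical point of $F_\lambda$ has $z_3=0$ and belongs to the following list.

(C0) $z_1=0$ and $|z_2|=B_0$. The corresponding loop has period $2\pi/3$.

(CA) A point of type (A) with $\ell(x)=\lambda$. This occurs only for $\lambda>0$, at a single value $x(\lambda)$. This value depends continuously on $\lambda$, and $x(\lambda_1)=\sqrt2$ gives $\gamma$.

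(CB) A point of type (B) with $\ell(x)-\lambda=6\delta x$. Since $\ell(x)\le3\delta x$ for $x\le x_0$, this forces $\lambda<0$ and $x\le|\lambda|/(3\delta)$.

\smallskip
{\bf Step 3.} {\it The family for $1\le s\le2$.}

Put $\lambda=\lambda_1(3-2s)$. Choose a smooth function $\kappa$ on $[-\lambda_1,\lambda_1]$ with $|\kappa|\le1$ and
$$\kappa(\lambda)=\lambda\ \hbox{ for }\lambda\le\lambda_1/2,\qquad \kappa(\lambda)>-x(\lambda)^2\ \hbox{ for }\lambda>0,\qquad\kappa(\lambda_1)<0 .$$
Let $k(1)=0$ and $k'(s)=\lambda_1\kappa(\lambda)$. Define
$$L_s=K[F_\lambda]-(s-1)E+k(s)+c .$$
The constant $c\in(0,\sigma)$ does not affect loops or slopes here, and is fixed in Step 4.

There is $c_2>0$ such that, for all small $\eta$, the mean of $E$ is at least $c_2$ along every loop of $L_s$ not contained in $N'$. Otherwise, letting $\eta\to0$, a sequence of such loops would converge to a loop of $K[F_*]-(s-1)E$ along which $E=0$. The limit lies in $N'$, and hence in $M$ by Lemma 3.1. This is impossible, because $M$ is in the interior of $N'$. Loops not contained in $N'$ therefore have slope at most $-c_2+O(\eta)$, which is negative for small $\eta$.

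A loop in $N'$ comes from the list above and has slope
$$\lambda_1\big(x^2+\kappa(\lambda)\big).$$
This is positive in case (CA). In case (CB) it is at most $\lambda_1(\lambda^2/(9\delta^2)+\lambda)$, which is negative if $\eta<9\delta^2$. In case (C0) the loop is not simple, and its slope is negative at $\lambda=\pm\lambda_1$.

This proves (ii) for $1\le s\le2$, and (iii) at $s=2$. At $s=1$, the right slope is positive for $\gamma$ and negative for all other loops.

\smallskip
{\bf Step 4.} {\it The family for $0\le s\le1$.}

Let $V=K[F_{\lambda_1}]-K$. The function $F_{\lambda_1}-F_*$ is $O(\eta)$ in $C^2$, and it vanishes together with its gradient on $\gamma$. By (\ref{hess}) and the choice of $N$, we may fix $\eta$ so small that Step 3 applies, $-3\sigma\le V\le0$, and $V=0$ only on $\gamma$. Put
$$L_s=K+s(V+c).$$

Near $\gamma$, $L_s$ equals $\mu+(1-s)F^0+sF_{\lambda_1}$ up to a constant. The function $(1-s)F^0+sF_{\lambda_1}$ is invariant there, and its Hessian has norm less than $1$. At $\gamma$ this Hessian is positive in the radial $z_1$-direction and negative in the $z_2$- and $z_3$-planes. So $\gamma$ is a nondegenerate critical orbit for all $s\in[0,1]$. By Lemma 3.1, it is the only loop of $L_s$ in a neighborhood independent of $s$.

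It follows that the mean of $V$ along every other loop is at most $-c_1$, for some $c_1>0$ independent of $s$. Otherwise a sequence of other loops would converge to a loop contained in $\{V=0\}=\gamma$. Choose $0<c<\min(c_1,\sigma)$. Then $\gamma$ has slope $c>0$, and all other loops have negative slope.

This completes (ii) and (iii). Property (i) is immediate from the formulas when $\eta$ is small. \hb

We now use the even coordinate $p$ as the parameter of the family.

\medskip
{\bf Lemma 4.5.} {\it For every small $p_0>0$ there is a smooth family $K_p$, $p\in\R$, of $\iota$-invariant functions on $Z$ such that no simple loop has slope zero, and such that $W_p=K_p-K_0+\ep p^2/2$ has the following properties. It vanishes for $|p|\ge3p_0$. It depends only on $p$ outside a fixed compact subset of the interior of $Z_1$. It satisfies $|W_p|\le Cp_0^2$ and $|\partial_pW_p|\le Cp_0$, where $C$ is an absolute constant.}
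\medskip

(In this lemma $K_0$ continues to denote the function fixed before Lemma 4.2, not the member of the family at $p=0$.)

\medskip
{\bf Proof.} Let $h(p)=-\ep p^2/2$, and apply Lemma 4.4 with $\sigma=\ep p_0^2/4$. Put
$$K_p=\left\{\begin{array}{ll}K_0+h(p),& p\le-p_0\ \hbox{ or }\ p\ge2p_0,\\ L_{1+p/p_0}+h(-p_0),& -p_0\le p\le p_0,\end{array}\right.$$
and interpolate linearly on $[p_0,2p_0]$. Since $h(-p_0)-h(2p_0)=6\sigma$, we have $\partial_pK_p<0$ everywhere on that interval. By Lemma 4.4, no simple loop has slope zero. At each of the four corners $p_c\in\{-p_0,0,p_0,2p_0\}$, the two one-sided slopes of every loop are nonzero and have the same sign.

Near a corner write $K_p=A_p+|p-p_c|V_p$ with $A$ and $V$ smooth. Replace $|p-p_c|$ by a smooth function which agrees with it for $|p-p_c|\ge\tau$ and has derivative in $[-1,1]$. As $\tau\to0$, loops with parameter in the altered interval subconverge to loops at $p_c$. Their slopes subconverge to convex combinations of the one-sided slopes. So none of them has slope zero when $\tau$ is small. \hb

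{\bf Proof of Proposition 4.1.} We first construct an admissible function on $\C^4$. Let $q_0>0$ be small, and let $p_0$ be much smaller than $q_0$. Choose a smooth even function $g$ with $g(0)=0$ and
$$g'=0\ \hbox{ on }[0,q_0],\qquad -\ep q\le g'<0\ \hbox{ for }q>q_0,\qquad g'=-\ep q\ \hbox{ for }q\ge2q_0 .$$
Let $\beta(q)$ equal $1$ for $|q|\le2q_0$ and vanish for $|q|\ge3q_0$, with $|\beta'|\le2/q_0$.

Fix, independently of $q_0$, two more cut-offs. The first, $\zeta(\rho,I_3)$, is supported in $Z$ and equals $1$ on $Z_1$. The second, $\chi_D$, is supported in $D$ and equals $1$ near $0$. On $Z\times D$ put
$$H_2=H_1+\zeta\chi_DY,\qquad Y=g(q)+\tfrac\ep2q^2+\beta(q)W_p(z),$$
and put $H_2=H_1$ elsewhere. The function $H_2$ is even. Both $Y$ and its $(p,q)$-gradient tend uniformly to $0$ as $q_0\to0$. In particular $H_2$ is positive off the origin.

The set $Z\times D$ is invariant, and there is no nonconstant loop outside it. Outside a compact subset of the interior of $Z_1$, the quantities $\rho$ and $I_3$ are conserved. So a loop $(z,p,q)$ has $z$ either always in $Z_1$ or never in $Z_1$. In the second case the equation for $z$ is a uniformly small perturbation of that of $K_0$. Since $K_0$ has no loop in the compact set ${\rm supp}\,\zeta\setminus{\rm int}\,Z_1$, or outside ${\rm supp}\,\zeta$, this case does not occur for small $q_0$. Hence $z$ lies in $Z_1$.

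The variable $w=p+iq$ satisfies $\dot w=-i\ep w+o(1)$ as $q_0\to0$. By periodicity $w$ is uniformly small, so the loop lies where $\chi_D=1$. There
$$H_2=K_0(z)-\tfrac\ep2p^2+g(q)+\beta(q)W_p(z),\qquad\dot p=-\partial_qH_2,\qquad\dot q=\partial_pH_2 .$$
We have $\partial_qH_2=0$ for $|q|\le q_0$. Since $|\beta'W_p|\le2Cp_0^2/q_0\le\ep q_0$, we also have
$$q\,\partial_qH_2<0,\qquad|\partial_qH_2|\le2\ep|q|\qquad\hbox{for }|q|>q_0 .$$

We claim that $q_1=\max|q(t)|$ is at most $q_0$. Suppose not. Since $\dot p$ has mean zero, $q$ takes both signs, so its oscillation is at least $q_1$. Since $\dot q$ has mean zero, we have $|p|<3p_0$ at some time. Hence $\max|p|\le3p_0+4\pi\ep q_1$, and
$$q_1\le2\pi\max|\dot q|\le2\pi(\ep\max|p|+Cp_0)\le8\pi^2\ep^2q_1+C'p_0 .$$
As $8\pi^2\ep^2<1/2$, this gives $q_1\le2C'p_0<q_0$, a contradiction.

Consequently $p$ is constant, $z$ is a loop of $K_p$, and $\dot q=\partial_pK_p(z)$. Periodicity of $q$ says that $z$ has slope zero. By Lemma 4.5, $z$ has period $2\pi/k$ for some $k\ge2$. Then $\dot q$ has period $2\pi/k$ and mean zero, so $q$ has period $2\pi/k$ as well. Thus the loop $(z,p,q)$ is not simple, and $H_2$ is admissible.

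On $\C^n$ the function $H_2+\frac12\sum_{j\ge5}I_j$ is admissible too, since its loops have $z_j=0$ for $j\ge5$. Near $0$ it is quadratic, with all frequencies less than $1$. Up to a bounded function with bounded gradient, it is the quadratic form with frequencies
$$(1+\tfrac\ep2,\ 1-\tfrac\ep2,\ 1-\tfrac\ep2,\ 1-\tfrac\ep2,\ \tfrac12,\ \ldots,\ \tfrac12).$$
Lemma 3.2 gives $\omega^{(0)}\to\omega^{(1)}$. \hb

\section{Proof of the main theorem}

In this section we combine the transitions and adjust the growth at zero and at infinity.

\medskip
{\bf Proof of Theorem 1.1.} Propositions 4.1 and 3.3 give
$$\omega^{(0)}\to\omega^{(1)}\to\cdots\to\omega^{(n)} .$$
So there is an admissible function $G$ equal to $|z|^2/4$ near $0$ and to $3|z|^2/4$ outside a compact set. Choose $0<t_0<t_1$ such that $G=|z|^2/4$ near $\{G\le t_0\}$ and $G=3|z|^2/4$ near $\{G\ge t_1\}$.

Let $c=T/2\pi$. Choose a smooth function $\Phi$ on $[0,\infty)$ such that
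\begin{align*}
&\Phi(t)=16ct^2\ \hbox{ near }0,&&0<\Phi'<2\ \hbox{ on }(0,t_0),\\
&\Phi(t)=t\ \hbox{ on }[t_0,t_1],&&\Phi'\ge1\ \hbox{ on }(t_1,\infty),\\
&\Phi(t)=\tfrac{16}9ct^2\ \hbox{ near }\infty .
\end{align*}
The function $G$ is constant along solutions of $\Phi(G)$. On $\{0<G<t_0\}$ every solution has minimal period $4\pi/\Phi'(G)>2\pi$. On $\{G>t_1\}$ every solution has minimal period $4\pi/(3\Phi'(G))<2\pi$. On $\{t_0\le G\le t_1\}$ the solutions are those of $G$, and none is a simple loop. Hence $\Phi(G)$ has no solution of minimal period $2\pi$.

Therefore $H=c^{-1}\Phi(G)$ has no solution of minimal period $2\pi c=T$. It is smooth, even and positive off the origin, and it equals $|z|^4$ near $0$ and outside a compact set. In particular it satisfies (H1)--(H4). \hb

\end{document}
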